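# The Probability of Byzantine Agreement Beyond One Third

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Byzantine generals problem is considered when $t\ge n/3$ of the $n$ processors may be faulty and there is no trusted setup, so that agreement cannot be guaranteed. Graham and Yao posed the problem of finding the best achievable agreement probability $\beta_{n,t}$, and solved it for three processors. It is shown here that $\beta_{n,t}$ stays bounded away from zero as $n$ grows if and only if $t/n$ stays bounded below one half. More precisely, with $m=n/\max\{1,n-2t\}$, it lies between $2^{-O(m^{11})}$ and $2^{2-m/4}$, and it is $2^{-\Theta(n)}$ for every $t\ge n/2$. Achievability is proved by constructing a common coin of constant fairness against $(1/2-\epsilon)n$ static faults, with no broadcast channel, private channels or cryptography. The converse is proved by letting the faulty processors play a separate zero-sum game for the output of each of many honest groups. A weaker adversary, which can neither eavesdrop nor wait for messages, is also considered, and the threshold is shown to be the same.

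## I. Introduction

We consider $n$ processors joined in pairs by authenticated channels. One of them, the sender, holds a bit. An unknown set of at most $t$ processors, possibly including the sender, is *faulty* and controlled by an adversary. The others are *honest*. The honest processors must all output the same bit, and this must be the sender's bit if the sender is honest.

Without signatures or other setup, this can be guaranteed only when $t<n/3$ [1], [2]. Beyond that point a protocol can still succeed with some probability. For example, if every processor outputs an independent random bit, it succeeds with probability at least $2^{-n}$. One expects to do better by correlating the random choices. However, the usual ways of doing so rely on a broadcast channel, which is exactly what is missing.

In this paper we ask whether the best success probability must vanish in a large network. We find that the answer changes at $t/n=1/2$.

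### A. Related Work

Karlin and Yao [3] showed that no protocol succeeds with probability above $2/3$ when $t\ge n/3$. Graham and Yao [4] introduced the optimal probability $\beta_{n,t}$ and proved that $\beta_{3,1}=(\sqrt5-1)/2$. For a restricted version of the problem, they also gave an upper bound that tends to zero as $t/n\to1$. For a fixed ratio $t/n$ strictly between $1/3$ and $1$, we know of no earlier upper bound that vanishes with $n$, and of no earlier lower bound that does not.

Our protocol is a common coin. Ben-Or's coin [5] needs no setup, but its fairness is exponentially small when $t$ is linear in $n$. Feldman and Micali [6] obtained constant fairness for $t<n/3$ using private channels. Katz and Koo [7] reached $t<n/2$ using signatures and a public-key infrastructure. Against an adversary who sees everything, the point-to-point protocols of [8], [9] require $t<n/3$. The leader elections of Boppana and Narayanan [10] and Feige [11] tolerate $(1/2-\epsilon)n$ faults, but they assume a broadcast channel. Cohen, Haitner, Omri and Rotem [12] proved that, without broadcast, a third of the processors can force the outcome of any coin on which the honest processors always agree. Our coin is allowed to end in disagreement, so that result does not apply to it.

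Several known techniques appear in the proofs. The converses use the scenario argument of Fischer, Lynch and Merritt [13]. One combines it with the classical form of Kitaev's product bound for coin flipping [14], and the other with a first-moment argument for independent sets going back to Bollobás [15]. The protocol uses Feige's lightest-bin rule [11], approximate agreement [16], rotating kings [17], and the recording of disputes [18]. Lemma 3 is an uncrossing argument of the kind used by Nemhauser and Trotter [19] and Hamidoune [20].

### B. Measuring Partial Success

We judge a protocol by its probability of success against the worst adversary and input. The parameters that govern this probability are

$$k\triangleq\max\{1,\,n-2t\},\qquad m\triangleq n/k .$$

When $t<n/2$, any two possible honest sets share at least $k$ processors. The faulty processors together with any $k$ honest ones can therefore pose as the honest set. They can do this with about $m/2$ disjoint honest groups at once. If $t=(1/2-\epsilon)n$, then $m=1/(2\epsilon)$.

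### C. Adversary Capabilities

The adversary knows the protocol, has unlimited computing power, and chooses the faulty set before the execution begins. It is *rushing* if it may wait for the honest messages of a round before sending its own. It has *full information* if it is rushing and also sees all messages and all coins tossed so far. With *private channels* it sees only the messages addressed to faulty processors.

Our protocol withstands a full-information adversary. Both converses hold even with private channels.

### D. Main Results

Theorem 1 bounds the success probability against rushing adversaries from both sides in terms of $m$. Theorem 2 shows that it also vanishes as $m\to\infty$ against non-rushing adversaries.

The main difficulty is achievability. The protocol first gives each honest processor a short list of leaders, such that some honest leader is on every list. It does so by running a number of elections that depends only on $m$. A convexity argument shows that, during at least one of them, some $k/2$ honest processors listen to nearly the same set and hear the same things from nearly all of it. That set may have a faulty majority. We show that these honest processors can nevertheless simulate a broadcast channel among themselves, which is enough to nominate an honest leader.

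Each leader then draws small committees. A faulty leader is unlikely to get a committee with a faulty majority accepted, while the honest leader supplies almost everyone with an acceptable committee. The total number of honest committee members depends only on $m$. With constant probability they all toss the same bit.

### E. Randomization

The adversary can decide which election works, and for whom, after seeing the coins. We therefore cannot condition on that choice. Instead, we use the fact that only $O(m)$ different strings can each be held by $k/2$ honest processors. The random choices are shown to be good for all such strings at once.

Section II describes the three-processor case. Section III gives the model and Theorem 1, and Section IV gives its consequences. Theorem 1 is proved in Section V. The non-rushing result is stated in Section VI and proved in Section VII. Section VIII concludes.

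## II. Three Processor Example

This section is motivation only and is not used in the proofs.

### A. Potential Adversary Techniques

Let $n=3$ and $t=1$, call the receivers $A$ and $B$, and suppose a protocol succeeds with probability $\beta$. A faulty sender can act toward $A$ as if its bit were $+1$, and toward $B$ as if it were $-1$. Since $B$ might be the faulty one, $A$ must output $+1$ with probability at least $\beta$ whatever $B$ does. The same holds for $B$ and $-1$. Guarantees of this kind against rushing opponents multiply, so the receivers disagree with probability at least $\beta^2$. Thus $\beta\le1-\beta^2$, which recovers the upper bound of [4].

When $m$ is large, the adversary can make many groups insist on conflicting bits. Each group contributes one factor, and the success probability becomes exponentially small in $m$.

### B. A Simple Scheme

With three processors, independent coins succeed with constant probability, because only three tosses have to coincide. In a large network we aim for the same effect. We do not try to make the honest processors agree on whose coins to follow. We only limit the total number of honest coins that they follow.

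## III. Rushing Model and Result

### A. Notation

Let $[n]=\{1,\dots,n\}$. Bits take values in $\{-1,+1\}$, and $\operatorname{sign}(0)=+1$. For real $x$ and $d>0$, let $[x]_d$ be the point of $[-d,d]$ nearest to $x$. The symmetric difference of two sets is $A\triangle B$.

### B. Communication Protocol

A protocol has a fixed finite number of synchronous rounds and finite message alphabets, both of arbitrary size. In each round, an honest processor may toss private coins. It then sends each processor a message that depends on its input, its coins, and what it received in earlier rounds. The recipient knows who sent each message. Missing or malformed messages are read as a default symbol. At the end, each honest processor outputs a bit. The processors share no randomness or other setup.

### C. Problem Statement and Main Result

An execution *succeeds* if all honest outputs are equal and, when the sender is honest, equal to its input. Let $\beta_{n,t}$ be the supremum over protocols of the worst-case success probability against full-information adversaries with at most $t$ faults. Define $\beta^{\rm pr}_{n,t}$ in the same way for rushing adversaries with private channels.

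A protocol without inputs is a *common coin of fairness $c$* if, for each bit $b$ and each full-information adversary, all honest processors output $b$ with probability at least $c$. Let $\kappa_{n,t}$ be the supremum of the achievable fairness. A common coin of fairness $c$ succeeds with probability at least $c$ whatever the sender's input is. Hence $\kappa_{n,t}\le\beta_{n,t}\le\beta^{\rm pr}_{n,t}$.

**Theorem 1.** *There is an absolute constant $C$ such that, for all $n\ge3$ and $0\le t<n$,*

$$2^{-\min\{n,\;Cm^{11}\}}\ \le\ \kappa_{n,t}\ \le\ \beta_{n,t}\ \le\ \beta^{\rm pr}_{n,t}\ \le\ 2^{\,2-m/4}.$$

The proof is in Section V.

## IV. Properties of the Agreement Probability

For any sequence $t=t(n)$, Theorem 1 gives

$$\liminf_{n\to\infty}\beta_{n,t}>0\quad\Longleftrightarrow\quad\limsup_{n\to\infty}\frac tn<\frac12. \tag{1}$$

In particular, against $t\le(1/2-\epsilon)n$ faults there is a common coin of fairness $2^{-O(\epsilon^{-11})}$, independent of $n$.

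If $t\ge(n-1)/2$, then $m=n$, and

$$2^{-n}\le\beta_{n,t}\le2^{\,2-n/4}.$$

In this range, communication improves on independent guessing by at most a constant factor in the exponent. This includes $n=2t+1$, where the honest processors still have a majority.

Between these regimes, $\log\log(1/\beta_{n,t})=\Theta(\log m)$ as $m\to\infty$. All these statements also hold for $\kappa_{n,t}$ and $\beta^{\rm pr}_{n,t}$.

## V. Proof of Theorem 1

### A. Converse

An *agent* is a randomized machine that exchanges messages in rounds. What it sends in a round depends only on its own coins and on messages from earlier rounds. The following is a classical form of the product bound in [14].

**Lemma 1.** *Let finitely many agents with independent coins interact for finitely many rounds, using finite alphabets. Let $E_i$ be an event determined by the coins and messages of agent $i$. Let $p_i$ be the largest probability of $E_i$ when all the other agents are replaced by one rushing opponent. Then $\Pr(\bigcap_iE_i)\le\prod_ip_i$.*

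*Proof.* At any moment, let $V_i$ be the largest conditional probability of $E_i$ that a rushing opponent can achieve, given the messages agent $i$ has sent and received so far. Initially $V_i=p_i$.

A transcript places a separate condition on the coins of each agent. Given the transcript, the coins are therefore independent, and the law of agent $i$'s coins depends only on its own messages. Split each round into sending and delivery. During sending, the $V_i$ change independently and each keeps its conditional mean. During delivery no $V_i$ increases, since the opponent could have chosen the delivered messages. Thus $\prod_iV_i$ is a supermartingale. Its final value is the conditional probability of $\bigcap_iE_i$ given the transcript. ∎

Let

$$g\triangleq\left\lfloor\frac{n-2+k}{2k}\right\rfloor\ \ge\ \frac m2-1 . \tag{2}$$

If $g<2$ the upper bound is trivial, so assume $g\ge2$. Since $(2g-1)k\le n-2$, we can divide the processors into blocks $B_1,\dots,B_{2g-1}$ of size $k$ and two nonempty sets $Y,Z$ whose sizes differ by at most one. Put the sender in $Z$. Fix one processor in each block, and call its output the output of the block. Write $B_S=\bigcup_{i\in S}B_i$.

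Define a bipartite graph $\Gamma$. Each side consists of all $g$-element subsets of $[2g-1]$, and has $\nu=\binom{2g-1}{g}$ vertices. A left vertex $S$ is joined to a right vertex $S'$ when $|S\cap S'|=1$. If $S\cap S'=\{i\}$, we say that the edge *carries* $B_i$. In that case $S\cup S'=[2g-1]$. Every vertex has exactly one edge carrying each of its $g$ blocks.

A left vertex $S$ stands for the honest set $Y\cup B_S$. A right vertex $S'$ stands for the honest set $Z\cup B_{S'}$. In either case there are at most $\lceil(n-k)/2\rceil\le t$ other processors.

Fix a protocol with worst-case success probability $\beta>0$ against rushing adversaries with private channels. For an edge $e=(S,S')$ carrying $B_i$, and a bit $x$, consider the following game. The block $B_i$ runs the protocol honestly. The left player controls $Y\cup B_{S\setminus\{i\}}$, and the right player controls $Z\cup B_{S'\setminus\{i\}}$. In each round, each player sees the messages from $B_i$ to its own processors and then chooses their messages to $B_i$. The right player wins if the block outputs $x$.

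This is a finite zero-sum game. By the minimax theorem, it has a value $v_x(e)$ and optimal mixed strategies for both players.

First suppose the honest set is that of a right vertex $S'$, and the input is $x$. For every edge at $S'$, the faulty set is exactly the set controlled by the left player. The adversary plays an independent optimal left strategy against each block, and sends default messages to $Z$.

Regard each block, together with the strategy played against it, as one agent. Regard $Z$ as one more agent, whose event is the sure event. A rushing opponent of a block's agent is just a right player, so it obtains output $x$ with probability at most $v_x(e)$. Success requires every block to output $x$. By Lemma 1,

$$\beta\le\prod_{e\ni S'}v_x(e). \tag{3}$$

Next suppose the honest set is that of a left vertex $S$. Choose any bits $x_e$ for the edges at $S$. The adversary plays an independent optimal right strategy for $x_e$ against the block carried by $e$, and sends default messages to $Y$. Agreement on $-x$ requires every block with $x_e=x$ to avoid outputting $x$. Lemma 1 now gives

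$$\beta\le\sum_{x=\pm1}\ \prod_{e\ni S:\ x_e=x}\bigl(1-v_x(e)\bigr). \tag{4}$$

Multiply (3) over both bits and all $\nu$ right vertices. Since there are also $\nu$ left vertices, some $S$ satisfies $\prod_{e\ni S}v_{+1}(e)v_{-1}(e)\ge\beta^2$. Assign bits $x_e$ to its edges so that each bit is used at least $\lfloor g/2\rfloor$ times. After negating all of them if necessary, we have $\prod_{e\ni S}v_{x_e}(e)\ge\beta$.

One of the two terms in (4), say that of $x$, is at least $\beta/2$. Since all the values lie in $[0,1]$,

$$\frac{\beta^2}{2}\le\prod_{e\ni S:\ x_e=x}v_x(e)\bigl(1-v_x(e)\bigr)\le4^{-\lfloor g/2\rfloor}.$$

By (2), $\beta\le2^{1-g/2}\le2^{2-m/4}$. This proves the converse.

### B. Achievability Preliminaries

Independent random outputs give $\kappa_{n,t}\ge2^{-n}$. This settles the case $t\ge n/2$, so assume $t<n/2$. Let $h=n-t=(n+k)/2$. Fix a set $\mathcal H$ of exactly $h$ honest processors. Until the last step of the analysis, we assume nothing about the other $t$ processors.

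We first need a sampling lemma. For $\theta,\delta\in(0,1]$ and $K\ge1$, let

$$\sigma(\theta,K,\delta)\triangleq32\,\theta^{-2}\bigl(8+\ln(K/\delta)\bigr).$$

**Lemma 2.** *Suppose that in each of $D$ steps every member of $\mathcal H$ tosses a fresh fair bit. For a string $z$, let $N(z)$ be the number of members whose first $|z|$ tosses spell $z$. For $0\le d\le D$, let $\mathcal Z_d$ be a random set of at most $K$ strings of length $d$. Assume that $\mathcal Z_d$ is determined before the tosses of step $d+1$, and that every string in $\mathcal Z_{d+1}$ extends one in $\mathcal Z_d$. If $h2^{-D}\ge\sigma(\theta,K,\delta)$, then with probability at least $1-\delta$,*

$$|N(z)-h2^{-D}|\le\theta h2^{-D}\qquad\text{for all }z\in\mathcal Z_D .$$

*Proof.* Let $\mu_d=h2^{-d}$, $\theta_d=\theta(3/4)^{D-d}$ and $A=\theta^2\mu_D/32$. Call a string $z$ of length $d$ *typical* if $|N(z)-\mu_d|\le\theta_d\mu_d$. The empty string is typical.

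Let $z\in\mathcal Z_d$ be typical, so that $N(z)\le4\mu_{d+1}$. Both extensions of $z$ are typical if their counts are within $\theta_{d+1}\mu_{d+1}/4$ of $N(z)/2$. By Hoeffding's inequality, the conditional probability that this fails is at most

$$2\exp\bigl(-\theta_{d+1}^2\mu_{d+1}/32\bigr)=2\exp\bigl(-A(9/8)^{D-d-1}\bigr).$$

We have $A\ge8+\ln(K/\delta)$, and so $A(9/8)^i\ge A+i$. The total failure probability is at most $2K\sum_{i\ge0}\exp(-A-i)\le\delta$. ∎

The first part of the protocol follows an *echo rule*. In each round, an honest processor sends the same message to everyone, including itself. Besides its other contents, this message quotes in full the $n$ messages that the processor received in the previous round.

For $p\in\mathcal H$, define a graph $G_p^r$ on $[n]$, with loops allowed, from the messages $p$ receives in rounds $1,\dots,r$. Join $i$ and $j$ if, for every $s<r$, the round-$(s+1)$ message from $i$ quotes for $j$ exactly what $p$ received from $j$ in round $s$, and the same holds with $i$ and $j$ exchanged. The graph $G_p^0$ is complete, and edges can only disappear as $r$ grows.

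A pair of sets $I\subset J\subset[n]$ is *admissible for $(p,r)$* if every $i\in I$ is joined to every $j\in J$ in $G_p^r$. For $\lambda\in[0,1]$, its *$\lambda$-value* is $\lambda|I|+|J|$. The pair $(\mathcal H,\mathcal H)$ is always admissible.

**Lemma 3.** *Let $(I,J)$ be admissible for $(p,r)$, where $p\in\mathcal H$.*

*(a) If $r\ge1$ and $q\in I\cap\mathcal H$, then $p$ and $q$ received the same messages from $J$ in all rounds before $r$. Moreover, $(I,J)$ is admissible for $(q,r-1)$.*

*(b) Suppose $(I,J)$ has the largest $\lambda$-value among the pairs admissible for $(p,r)$, and let $(I',J')$ be any such pair. Then $(I\cap I',J\cup J')$ is admissible for $(p,r)$, and its $\lambda$-value is at least that of $(I',J')$.*

*Proof.* For (a), $q$ quotes truthfully, and its quotations of members of $J$ match what $p$ received. The edges of $G_q^{r-1}$ inside $J$ depend only on these messages, so they coincide with those of $G_p^{r-1}$.

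For (b), admissibility is immediate. Let $X=I\cup I'$ and $X'=J\cap J'$. Every member of $X$ is joined to every member of $X'$, so $(X\cap X',X\cup X')$ is admissible. Since $\lambda\le1$,

$$\lambda|X|+|X'|\le\lambda|X\cap X'|+|X\cup X'|\le\lambda|I|+|J|.$$

The claim now follows from the identity

$$\bigl(\lambda|I\cap I'|+|J\cup J'|\bigr)+\bigl(\lambda|X|+|X'|\bigr)=\bigl(\lambda|I|+|J|\bigr)+\bigl(\lambda|I'|+|J'|\bigr).$$

∎

### C. Protocol Procedure

*1) Parameters:* Let

$$M=\lceil m\rceil,\qquad U=128M,\qquad\eta=\frac1{2M(U+1)},\qquad T=\frac{2U}{\eta},$$

and let $\lambda_\ell=1-\ell\eta$ for $0\le\ell\le U+1$. Let $\omega=k/32$, $\gamma=1-k/(4n)$ and $\zeta=6^{-n}/4$. Fix an integer $\rho$ with $\gamma^\rho\le\zeta$. Finally, let

$$\sigma_1=\sigma\Bigl(\tfrac12,\,2M,\,\tfrac1{10UT}\Bigr),\qquad W=\lceil8MUT\sigma_1\rceil,\qquad L=2MW,$$

$$R=\lceil3M\ln(20M)\rceil,\qquad\sigma_2=\sigma\Bigl(\tfrac1{5M},\,M,\,\tfrac1{10MLR}\Bigr).$$

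If $h<\max\{\sigma_1,\sigma_2\}$, then $n=O(M^2\log2M)$, and the bound $2^{-n}$ suffices. Otherwise, choose integers $D_1,D_2\ge0$ such that $\sigma_i\le h2^{-D_i}<2\sigma_i$.

*2) Stages:* The protocol begins with $T$ stages, all under the echo rule. Stage $\tau$ ends at a fixed round $r_\tau$, and $r_0=0$. It consists of $U$ elections, one after another, followed by one round of echoes only.

For election $\ell\in[U]$ of stage $\tau$, processor $q$ picks a pair $(A_q,J_q)$ of largest $\lambda_\ell$-value among those admissible for $(q,r_{\tau-1})$. It uses the set $A_q$ in the next two subroutines.

*3) Soft Broadcast:* A processor $i$ sends a bit to everyone. After the next round, $q$ sets $x_q$ to the sum, over $a\in A_q$, of the bit that $a$ quotes for $i$. Then, for $s=0,\dots,\rho-1$, everyone sends its current number, and $q$ updates

$$x_q\leftarrow x_q+\frac1n\sum_{a\in A_q}[x_a-x_q]_{d_s},\qquad d_s=2\omega\gamma^s . \tag{5}$$

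Here $x_a$ is the number that $q$ received from $a$. The result at $q$ is $y_q=[4x_q/k]_1$. By induction on $s$, only finitely many numbers can arise in each round, and these form that round's alphabet.

*4) Exact Broadcast:* Processor $i$ soft-broadcasts its bit, and $q$ calls the result $u_q$. Then, for $c=1,\dots,n$ in turn, processor $c$ soft-broadcasts $\operatorname{sign}(u_c)$. With the result $y_q$, processor $q$ updates

$$u_q\leftarrow[4u_q+2y_q]_1 . \tag{6}$$

The final result at $q$ is $\operatorname{sign}(u_q)$.

*5) Election:* Each processor $q$ starts with an empty string $z_q$, and regards all $n^2$ ordered pairs of processors as surviving. There are $D_1$ steps.

In each step, every processor tosses a fresh bit and sends it to everyone. Then, for every pair $(i,j)$, processor $i$ exact-broadcasts the bit it received from $j$. Processor $q$ divides its surviving pairs into two classes according to these results. It keeps the smaller class, choosing $+1$ in a tie, and appends the bit of that class to $z_q$.

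At the end, $q$ *nominates* every $j$ for which at least $k/2$ pairs $(i,j)$ survive. At most $n^22^{-D_1}<4n\sigma_1$ pairs survive, so $q$ nominates at most $8M\sigma_1$ processors.

*6) Leader Lists:* After the last stage, each processor sends everyone the set of all its nominees. The alphabet for this message consists of the sets of size at most $W$. Processor $q$ lets $\Lambda_q$ be the set of names that appear in at least $k/2$ of the sets it receives. Thus $|\Lambda_q|\le L$.

*7) Sessions:* Every processor $c\in[n]$ now leads $R$ sessions. The sessions run one after another, and each has $D_2$ steps of two rounds. In the first round of a step, every processor tosses a fresh bit and sends it to everyone. In the second, the leader tosses another fresh bit and sends it to everyone.

Let $z_q$ now denote the string of leader's bits that $q$ received. Let $C_q$ be the set of processors whose first-round bits, as received by $q$, spell $z_q$. At the end of the session, $q$ reports $z_q$ to everyone if $c\in\Lambda_q$, and reports a blank otherwise. It *accepts* the session if at least $h$ processors report the string $z_q$ to it, and

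$$|C_q|\le(n+k/2)\,2^{-D_2}. \tag{7}$$

*8) Output:* After all sessions, every processor tosses one final bit and sends it to everyone. Processor $q$ takes the set $C_q$ from its first accepted session, and votes for the majority of the final bits it received from $C_q$. If it accepted no session, it votes $+1$. All votes are sent to everyone, and each processor outputs the majority of the votes it receives. Ties are resolved as $+1$.

### D. Existence of a Good Election

**Lemma 4.** *In every execution there are an election and a set $I\subset[n]$ such that, with $P=I\cap\mathcal H$:*

*(a) $|P|\ge k/2$.*

*(b) In that election, $|A_q\triangle I|\le\omega$ for every $q\in P$.*

*(c) Throughout that election, each member of $I$ sends identical messages to all members of $P$, and these messages quote the members of $P$ correctly.*

*Proof.* Let $\Phi_\tau(\lambda)$ be the largest $\lambda$-value of a pair admissible for $(p,r_\tau)$, maximized over $p\in\mathcal H$. This function is convex in $\lambda$, with slopes in $[0,n]$. It is nonincreasing in $\tau$. It lies between $n$ and $2n$, because $(\emptyset,[n])$ is always admissible.

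For $\tau\in[T]$ and $\ell\in[U]$, let

$$\Delta_{\tau,\ell}=\Phi_{\tau-1}(\lambda_{\ell-1})+\Phi_{\tau-1}(\lambda_{\ell+1})-2\Phi_\tau(\lambda_\ell).$$

This is a second difference of $\Phi_{\tau-1}$ plus the term $2\bigl(\Phi_{\tau-1}(\lambda_\ell)-\Phi_\tau(\lambda_\ell)\bigr)$. For fixed $\tau$, the second differences telescope to at most $\eta n$. For fixed $\ell$, the other terms telescope to at most $2n$. Hence some $(\tau,\ell)$ satisfies

$$\Delta_{\tau,\ell}\le\frac{\eta n}{U}+\frac{2n}{T}=\frac{2\eta n}{U}. \tag{8}$$

Take this election, and write $\lambda=\lambda_\ell$. Let $p\in\mathcal H$ and $(I,J)$ attain $\Phi_\tau(\lambda)$.

Apply Lemma 3(b) with $(I',J')=(\mathcal H,\mathcal H)$. Since $\lambda\ge1-1/(2M)$,

$$|P|+n\ge(1+\lambda)h\ge n+k-\frac h{2M}\ge n+\frac k2 .$$

This proves (a).

All rounds of the election come before $r_\tau$. By Lemma 3(a), every member of $P$ receives from $J\supset I$ the same messages as $p$ in those rounds. Each member of $I$ is joined to each member of $P$ in $G_p^{r_\tau}$, so its quotations of $P$ are correct. This proves (c).

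Call a pair *large* if it is admissible for $(q,r_{\tau-1})$ for some $q\in\mathcal H$, and has $\lambda$-value at least $\Phi_\tau(\lambda)$. Let $(I_1,J_1)$ and $(I_2,J_2)$ be large. Evaluating the first at $\lambda+\eta$ and the second at $\lambda-\eta$ gives $\Delta_{\tau,\ell}\ge\eta(|I_1|-|I_2|)$. By (8),

$$|I_1|-|I_2|\le2n/U. \tag{9}$$

Now fix $q\in P$. By Lemma 3(a), $(I,J)$ is admissible for $(q,r_{\tau-1})$, so it is large. The pair $(A_q,J_q)$ is optimal for $(q,r_{\tau-1})$, so it too is large. By Lemma 3(b), so is $(A_q\cap I,J_q\cup J)$. Two applications of (9) give

$$|A_q\triangle I|=\bigl(|A_q|-|A_q\cap I|\bigr)+\bigl(|I|-|A_q\cap I|\bigr)\le\frac{4n}U\le\frac k{32}.$$

This proves (b). ∎

We call an election with these properties *good*.

### E. Broadcast in a Good Election

**Lemma 5.** *In a good election, every exact broadcast gives the same result at all members of $P$. If the broadcasting processor is in $P$, that result is its bit.*

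*Proof.* We first prove two properties of soft broadcast:

1. The results at members of $P$ differ by at most $\zeta$.
2. If a member of $P$ soft-broadcasts $v$, then $y_q=v$ for all $q\in P$.

By Lemma 4(b) and (c), each initial $x_q$ with $q\in P$ is within $\omega$ of one common sum over $I$. These numbers therefore span an interval of length at most $d_0$.

Suppose they span an interval of length at most $d_s$ before update $s$. By Lemma 4(c), the function

$$\Psi(x)=x+\frac1n\sum_{a\in I}[x_a-x]_{d_s}$$

is the same for all members of $P$. On that interval, the terms with $a\in P$ are not clipped. The slopes of $\Psi$ there consequently lie in $[0,\,1-|P|/n]$. The update (5) differs from $\Psi(x_q)$ by at most $\omega d_s/n$. The new interval thus has length at most

$$\Bigl(1-\frac k{2n}+\frac{2\omega}n\Bigr)d_s\le d_{s+1}.$$

The results differ by at most $4d_\rho/k\le\zeta$. This is the first property.

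If a member of $P$ soft-broadcasts $v$, all of $I$ quote $v$. So initially $vx_q\ge|I|-\omega$. The updates move $x_q$ by a total of at most

$$\frac{|A_q|}n\sum_{s\ge0}d_s=\frac{8\omega|A_q|}k\le\frac{|I|+\omega}4 .$$

Since $|I|\ge k/2$, at the end we have $vx_q\ge\frac34|I|-\frac54\omega>k/4$. This is the second property.

Now consider exact broadcast. By the first property, the numbers $u_q$ with $q\in P$ initially differ by at most $\zeta$. Update (6) changes a spread $d$ to at most $4d+2\zeta$. The spread therefore never exceeds $6^n\zeta=1/4$.

Consider the turn of some $c\in P$, and let $v=\operatorname{sign}(u_c)$. For every $q\in P$ we have $vu_q\ge-1/4$ and $y_q=v$. Hence (6) sets $u_q=v$. Once $u_q=\pm1$, update (6) leaves it unchanged, because $|y_q|\le1$. All members of $P$ therefore end with the same result. If the broadcasting processor is in $P$, then $u_q$ equals its bit from the start. ∎

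### F. Success Probability

Define the following error events:

- $\mathcal E_1$: no member of $\mathcal H$ belongs to all the lists $\Lambda_q$, $q\in\mathcal H$.
- $\mathcal E_2$: in some session, a popular string $z$ of length $D_2$ has $|N(z)-h2^{-D_2}|>h2^{-D_2}/(5M)$.
- $\mathcal E_3$: at least $k/2$ members of $\mathcal H$ accept no session.

Here $N(z)$ refers to the first-round tosses of the session. A string is *popular* in a session led by $c$ if it is a prefix of $z_q$ for at least $k$ processors $q\in\mathcal H$ with $c\in\Lambda_q$.

First consider $\mathcal E_1$. Fix any election. Let $\mathcal Z_d$ be the set of strings held after step $d$ by at least $k/2$ members of $\mathcal H$. These sets satisfy the assumptions of Lemma 2 with $K=2M$. By a union bound over all $UT$ elections, with probability at least $9/10$, every $z\in\mathcal Z_{D_1}$ in every election has $N(z)>0$.

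Suppose this holds, and take a good election. By Lemma 5, all members of $P$ keep the same surviving pairs and the same string $z$. Since $|P|\ge k/2$, this string is in $\mathcal Z_{D_1}$. Hence the tosses of some $j^*\in\mathcal H$ spell $z$.

Each $i\in P$ receives these tosses correctly, and its exact broadcasts deliver them to all of $P$. Thus all pairs $(i,j^*)$ with $i\in P$ survive, and every member of $P$ nominates $j^*$. It follows that $j^*\in\Lambda_q$ for all $q\in\mathcal H$. Therefore

$$\Pr(\mathcal E_1)\le1/10. \tag{10}$$

Next consider $\mathcal E_2$. A session can have popular strings only if its leader is on the lists of at least $k$ members of $\mathcal H$. There are at most $hLR/k\le MLR$ such sessions, and they are determined before any session begins. In each of them, the sets of popular strings of length $d$ satisfy the assumptions of Lemma 2 with $K=M$. Therefore

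$$\Pr(\mathcal E_2)\le1/10. \tag{11}$$

Now suppose $\mathcal E_1$ does not occur, and fix $j^*\in\mathcal H$ that is on all the lists of $\mathcal H$. In a session led by $j^*$, all $h$ members of $\mathcal H$ report the same string. A processor $q\in\mathcal H$ then accepts whenever (7) holds.

In each step, the first-round bits received by $q$ are fixed before $j^*$ tosses its bit as leader. Given everything before the session, each processor therefore lies in $C_q$ with probability exactly $2^{-D_2}$. By Markov's inequality, (7) fails with conditional probability at most

$$\frac n{n+k/2}=1-\frac1{2m+1}\le\exp\Bigl(-\frac1{3M}\Bigr).$$

So $q$ rejects all $R$ sessions of $j^*$ with probability at most $1/(20M)$. The expected number of such $q\in\mathcal H$ is at most $k/20$. By Markov's inequality again,

$$\Pr(\mathcal E_3\setminus\mathcal E_1)\le1/10. \tag{12}$$

By (10)–(12), with probability at least $7/10$ none of the three events occurs. Condition on any such history up to the end of the sessions.

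Suppose $q\in\mathcal H$ accepts a session. At least $h-t=k$ of the reports of $z_q$ came from $\mathcal H$, so $z_q$ is popular. Using (7),

$$2|C_q\cap\mathcal H|=2N(z_q)\ge\Bigl(1-\frac1{5M}\Bigr)2h\,2^{-D_2}\ge\Bigl(n+\frac{3k}5\Bigr)2^{-D_2}>|C_q| .$$

Thus $\mathcal H$ has a strict majority in every accepted set $C_q$.

Let $Q$ be the union of the sets $C_q\cap\mathcal H$, over all $q\in\mathcal H$ and all sessions accepted by $q$. Each of these sets is determined by the session and the popular string $z_q$, and has size at most $4\sigma_2$. Each member of $\mathcal H$ reports a string in at most $LR$ sessions. There are therefore at most $MLR$ pairs consisting of a session and a popular string of length $D_2$. Hence

$$|Q|\le4MLR\,\sigma_2 . \tag{13}$$

Fix a bit $b$. The set $Q$ is determined before the final tosses, so all its members toss $b$ with probability $2^{-|Q|}$. In that case every member of $\mathcal H$ that accepted a session votes for $b$. There are more than $h-k/2=n/2$ of them. Every honest processor, in $\mathcal H$ or not, then outputs $b$.

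It remains to evaluate (13). We have

$$UT=O(M^4),\quad L=O(M^6\log2M),\quad R=O(M\log2M),\quad\sigma_2=O(M^2\log2M).$$

Consequently

$$\kappa_{n,t}\ge\tfrac7{10}\,2^{-O(M^{10}\log^32M)}\ge2^{-Cm^{11}}$$

for an absolute constant $C$. This completes the proof of Theorem 1. ∎

## VI. Non-Rushing Adversaries

Lemma 1 depends on rushing. Without it, processors can exchange random bits simultaneously and use their product, which no participant can bias. One might therefore hope for constant success probability beyond $t=n/2$. This is not possible.

Let $\beta^{\rm nr}_{n,t}$ be the optimal success probability when channels are private and the faulty messages of each round may depend only on earlier rounds. Clearly $\beta^{\rm nr}_{n,t}\ge\beta^{\rm pr}_{n,t}$.

**Theorem 2.** *Let $g$ be as in (2). If $g\ge2$, then*

$$\beta^{\rm nr}_{n,t}\le\frac{12\ln g}{g}=O\Bigl(\frac{\log m}{m}\Bigr).$$

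*Consequently (1) also holds for $\beta^{\rm nr}_{n,t}$.*

## VII. Proof of Theorem 2

Fix a protocol with worst-case success probability $\beta>0$. We use the graph $\Gamma$ of Section V-A. An *$N$-lift* of $\Gamma$ has $N$ copies of each vertex, and a perfect matching between the copies of the two ends of each edge. Let $\alpha=\beta/3$ and $a=\lceil\alpha N\rceil$.

A *hole* in a lift is a choice of $a$ copies of every right vertex, and of $a$ copies of each of at least $\nu/2$ left vertices, with no edge between chosen copies.

### A. Every Large Lift Has a Hole

Build a network from the lift. Place a copy of $Y$ at each left vertex, and a copy of $Z$ at each right vertex. At each edge, place a copy of the block it carries. Two copies of processors communicate when both are located at the same vertex or on edges incident to it.

A processor in a block then has exactly one partner of every other name. Processors in copies of $Y$ and $Z$ lack some partners. They receive default messages from these, and their messages to these are discarded. Give the copies of the sender independent uniform inputs. Let every copy run the protocol honestly, with independent coins.

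Consider the processors at one vertex and on its incident edges. They form one of the honest sets of Section V-A. An adversary controlling the remaining names can simulate the rest of the network for them, without rushing or eavesdropping. It follows that:

- At each left vertex, the $g$ incident blocks have equal outputs with probability at least $\beta$.
- At each right vertex and for each bit $b$, the $g$ incident blocks all output $b$ with probability at least $\beta/2$.

The number of rounds and the degrees do not depend on $N$. Each of these events therefore depends only on coins and inputs within a bounded distance of its vertex. The number of copies of a given vertex at which it occurs thus has variance $O(N)$.

By Chebyshev's inequality, for all large $N$ every $N$-lift has an execution with two properties. Each left vertex of $\Gamma$ has at least $2a$ unanimous copies. Each right vertex has, for each bit, at least $a$ copies unanimous for that bit.

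For some bit $b$, at least $\nu/2$ left vertices then have $a$ copies unanimous for $b$. Choose these copies, together with $a$ copies of each right vertex that are unanimous for $-b$. An edge between two chosen copies would carry a block with both outputs. The chosen copies therefore form a hole.

### B. Holes in a Random Lift

Choose the matchings independently and uniformly. A random matching has no edge between two given sets of size $a$ with probability at most $(1-a/N)^a\le\exp(-\alpha a)$. A hole requires this for at least $g\nu/2$ matchings. The expected number of holes is therefore at most

$$2^\nu\binom Na^{2\nu}\exp\Bigl(-\frac{g\nu\alpha a}2\Bigr)\le2^\nu\exp\Bigl(\nu a\Bigl(2+2\ln\frac1\alpha-\frac{g\alpha}2\Bigr)\Bigr).$$

Every large lift has a hole, so this cannot tend to zero as $N\to\infty$. Hence $g\alpha\le4+4\ln(1/\alpha)$.

If $\ln(g\alpha)\ge1$, this gives $g\alpha\le4\ln g$. Otherwise $g\alpha<\exp(1)<4\ln2\le4\ln g$. In both cases $\beta=3\alpha\le12(\ln g)/g$. The last assertion of the theorem follows from this bound and the lower bound of Theorem 1. ∎

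## VIII. Conclusion

We determined when Byzantine agreement without setup can succeed with probability bounded away from zero. The fraction of faults must stay bounded below one half, whether the adversary has full information, only rushes, or does neither. The same condition characterizes common coins of constant fairness. For rushing adversaries and $t\ge(n-1)/2$, the optimal probability is $2^{-\Theta(n)}$.

We did not determine the exact value of $\beta_{n,t}$. Our bounds place $\log(1/\beta_{n,t})$ between the orders $m$ and $m^{11}$ for large $m$, and closing this gap remains open. The echo rule also makes the messages exponentially long, so an efficient version of the coin would be of interest. Finally, the protocol relies on small committees, and it does not withstand an adversary that chooses the faulty processors during the execution.
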